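\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ch}{\operatorname{ch}}

\title{Rational duality and the Jones index for smooth noncommutative tori.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that an irreducible smooth subalgebra or extension of finite index of
a simple noncommutative torus always has integer Jones index. Two such tori of
dimension $n$ are related by an irreducible smooth bimodule exactly when their
matrices lie in one orbit of $SO(n,n|\Q)$. Every smooth action of a unitary
fusion category factors through a weakly integral one. These results need no
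Diophantine condition. Under such a condition we also show that strongly outer
smooth actions are affine.
\end{abstract}

Let $\theta$ be a real antisymmetric $n\times n$ matrix, $n\ge2$, and put
$e(t)=e^{2\pi it}$. The noncommutative torus $A_\theta$ is the universal
$C^*$-algebra on unitaries $U_x$, $x\in\Z^n$, such that
\begin{equation}
U_xU_y=e((x\cdot\theta y)/2)\,U_{x+y}. \label{rel}
\end{equation}
The series $\sum a_xU_x$ with rapidly decreasing coefficients form the smooth
algebra $A^\infty_\theta$. It carries the derivations $\partial_jU_x=x_jU_x$
and the translations $\alpha_tU_x=e(t\cdot x)U_x$, $t\in\R^n$.
{\it We assume throughout that $\theta$ is nondegenerate}, that is,
$\theta x\notin\Z^n$ for $0\ne x\in\Z^n$. Then $A_\theta$ is simple and has a
unique tracial state $\tau$, and its weak closure $R_\theta$ is a factor of
type II$_1$.

The group $SO(n,n|\Q)$ of the quadratic form $x\cdot y$ on
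$V=\Q^n\oplus\Q^n$ acts on antisymmetric matrices, wherever the inverse
exists, by
$$
g\theta=(A\theta+B)(C\theta+D)^{-1},\qquad
g=\begin{pmatrix}A&B\\C&D\end{pmatrix}.
$$
Rieffel and Schwarz \cite{RS} proved that for $g\in SO(n,n|\Z)$ and generic
$\theta$ the smooth tori for $\theta$ and $g\theta$ are Morita equivalent. Li
\cite{L} proved this whenever $g\theta$ is defined. The converse was obtained
by Schwarz \cite{S} for equivalences carrying a compatible connection of
constant curvature, and by Elliott and Li \cite{EL} under a Diophantine
condition. The motivation was that Morita equivalence should be the form taken
by $T$-duality in M(atrix) theory \cite{CDS}.

String theory also has dualities which are not invertible. Bachas, Brunner and
Roggenkamp \cite{BBR} showed that the topological interfaces between toroidal
theories which preserve the currents are governed by the {\it rational}
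orthogonal group, an element $g$ being weighted by the integer
$$
K(g)=[\Z^{2n}:\Z^{2n}\cap g\Z^{2n}].
$$
For algebras, a non-invertible duality is a bimodule of finite Jones index
\cite{J}. At the $C^*$-level such bimodules are far from this picture. Evans
and Jones \cite{EJ} made the Haagerup--Izumi categories, the even part of the
$E_8$ subfactor and $PSU(2)_{15}$ act on noncommutative tori. We will show that
the smooth structure excludes these exotic symmetries, and that it singles out
the group $SO(n,n|\Q)$ and the numbers $K(g)$.

By a (smooth) {\it correspondence} from $\theta$ to $\theta'$ we mean a unital
$*$-homomorphism
$$
\varphi:A_\theta\to pM_m(A_{\theta'})p,
$$
where $p\neq0$ is a projection, such that the matrices $u_x=\varphi(U_x)$ have
entries in $A^\infty_{\theta'}$. By the Leibniz rule the derivatives of $u_x$
grow polynomially in $x$, so $\varphi$ is continuous on the smooth algebras. We
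identify $\varphi$ with the bimodule $X=p(A_{\theta'}^\infty)^m$. Composition
is then the tensor product of bimodules. Since the trace is unique, $\varphi$
extends to $R_\theta$, and $H(X)=pL^2(R_{\theta'})^m$ is an
$R_\theta$--$R_{\theta'}$ bimodule. Its right dimension is $d(X)=\tau(p)$,
where $\tau$ is extended to matrices without normalization. We write $d'(X)$
for its left dimension. The {\it index} of $X$ is $d(X)d'(X)$, which is the
Jones index of $\varphi(R_\theta)$ in $pM_m(R_{\theta'})p$. We call $X$
{\it irreducible} if this subfactor has trivial relative commutant. We call $X$
{\it two-sided} if the conjugate of $H(X)$ is isomorphic to $H(Y)$ for some
correspondence $Y$. The Morita equivalences of \cite{RS,L} are two-sided
correspondences of index 1.

We also allow one of the two algebras to be arbitrary. An inclusion of II$_1$
factors $R_\theta\subset M$ of finite index will be called {\it smooth} if the
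$R_\theta$-bimodule $L^2(M)$ is of the form $H(X)$. A subfactor
$Q\subset R_\theta$ of finite index is smooth if its basic construction is. This
holds, for example, if the expectation $E_Q$ preserves $A^\infty_\theta$ and has
a Pimsner--Popa basis $v_i$ in $A^\infty_\theta$; one takes
$\varphi(a)=(E_Q(v_i^*av_j))_{ij}$.
\medskip

{\bf Theorem 1.} Every irreducible smooth inclusion $Q\subset R_\theta$ or
$R_\theta\subset M$ has integer Jones index. So does every irreducible two-sided
correspondence.
\medskip

Sublattices of $\Z^n$ show that all positive integers occur. For the next
theorem put $L_\theta=\{(\theta y,y):y\in\R^n\}\subset V_\R$. We call $\theta$
{\it semistable} if $\dim(L_\theta\cap F_\R)\le\frac12\dim F$ for every
rational subspace $F\subset V$. This is automatic for $n=2$, and we will see
that for any $n$ it holds outside a countable union of algebraic hypersurfaces.
\medskip

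{\bf Theorem 2.} For $\theta$ and $\theta'$ of the same size $n$, the following
are equivalent.

(i) $\theta'=g\theta$ for some $g\in SO(n,n|\Q)$.

(ii) There is an irreducible correspondence from $\theta$ to $\theta'$.

(iii) There is an irreducible two-sided correspondence from $\theta$ to
$\theta'$.

\noindent For each $g$ as in (i) there is a correspondence as in (iii) of index
$K(g)$. Conversely, if $\theta$ is semistable, every correspondence as in (iii)
has index $r^2K(g)$ for some integer $r$ and some $g$ as in (i).
\medskip

For semistable $\theta$ the least index is therefore the least value of $K(g)$,
and the group $SO(n,n|\Z)$ of \cite{RS} corresponds to the value 1.

A {\it smooth action} of a unitary fusion category $\cC$ is a unitary tensor
functor from $\cC$ to the correspondences from $\theta$ to itself, the morphisms
being maps of $A_\theta^\infty$-bimodules. We use the same letter for an object
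and its image. The action is {\it strongly outer} if $X\mapsto H(X)$ is fully
faithful. A fusion category is {\it weakly integral} if the squares of the
dimensions of its simple objects are integers. Finally, $\theta$ is
{\it Diophantine} if ${\rm dist}(\theta x,\Z^n)^{-1}$ is polynomially bounded
for $0\ne x\in\Z^n$, as it is for almost every $\theta$.
\medskip

{\bf Theorem 3.} Let $\cC$ act smoothly on $A_\theta$.

(a) The summands of the bimodules $H(X)$, $X\in\cC$, form a weakly integral
fusion category. In particular, the dimension of each object of $\cC$ is a sum
of square roots of positive integers, and $\cC$ is itself weakly integral if the
action is strongly outer.

(b) Suppose that $\theta$ is Diophantine and the action is strongly outer. Then
$\cC$ is faithfully graded by a finite group of matrices $T=C\theta+D$, where
$g\in SO(n,n|\Q)$ and $g\theta=\theta$. The simple objects of degree 1 act by
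translations, and form a finite subgroup of $\R^n/(\Z^n+\theta\Z^n)$. Each
simple object of degree $T$ has a connection of constant curvature with
$[\nabla_j,u_x]=(Tx)_ju_x$.
\medskip

The proofs rest on one invariant, the slope of a correspondence, which is an
ergodic average of its logarithmic derivative. Averages of this kind define the
degree of a cocycle with values in a compact group \cite{F}. For an automorphism
the slope describes the action on derivations modulo approximately inner ones,
which goes back to \cite{BEJ,CEGJ}. The slope determines the diagonal of the
map on $K$-theory, and the integrality of that map then gives the theorems.
Comparing Chern characters through the spin representation is the method of
\cite{RS,S}, but we have to do without a connection of constant curvature. Weak
integrality arises from a grading in a similar way for symmetries of spin chains
\cite{I,JY}. We comment on the hypotheses after the proofs.

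We begin with the construction required in Theorem 2. It uses an elementary
divisor theorem of classical type.
\medskip

{\bf Lemma 1.} Let $g\in SO(n,n|\Q)$. Then $g=k_1ak_2$, where
$k_1,k_2\in SO(n,n|\Z)$, $a={\rm diag}(\Delta^{-1},\Delta)$ with $\Delta$ a
positive rational diagonal matrix, and $k_2\theta$ is defined.
\medskip

Proof. Let $\Gamma,\Gamma'$ be even unimodular lattices in $V$. Each has a
hyperbolic basis. We claim that $\Gamma$ has a hyperbolic basis $v_i,w_i$ such
that $\Delta_iv_i,\Delta_i^{-1}w_i$ is a basis of $\Gamma'$ for some
$\Delta_i>0$. For $n=1$ this holds because there are only two isotropic lines.

For $n\geq2$, let $r$ be the least positive integer with
$r\Gamma'\subset\Gamma$. By duality $r\Gamma\subset\Gamma'$. For each prime
$\ell\mid r$, some isotropic basis vector $v_\ell$ of $\Gamma'$ has
$rv_\ell\notin\ell\Gamma$. Weak approximation on the projective quadric gives a
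primitive isotropic $v\in\Gamma'$ which, for each such $\ell$, is proportional
to $v_\ell$ modulo $\ell\Gamma'$. The two lattices agree at the other primes, so
$rv$ is primitive in $\Gamma$. Choose $w\in\Gamma$ with $(rv,w)=1$, and make it
isotropic by adding a multiple of $rv$. Then $rv,w$ and $v,rw$ are hyperbolic
pairs in $\Gamma$ and $\Gamma'$ spanning the same plane. This plane splits off
from both lattices, and the claim follows by induction.

Take $\Gamma=\Z^{2n}$ and $\Gamma'=g^{-1}\Gamma$, and let $k_2$ carry the basis
$v_i,w_i$ to the standard one. Interchanging $v_1$ and $w_1$ if necessary, we
have $\det k_2=1$. Since $ak_2\Gamma'=\Gamma$, the matrix $k_1=g(ak_2)^{-1}$
lies in $SO(n,n|\Z)$.

Now $k\theta$ is defined exactly when $kL_\theta$ is transverse to
$L_\infty=\R^n\oplus0$. For antisymmetric $Z$ let $\mu(Z)(x,y)=(x,y+Zx)$. The
subspaces $\mu(-Z)L_\infty$ are dense in the connected family of maximal
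isotropic subspaces containing $L_\infty$. This family contains $k_2L_\infty$,
which is transverse to $k_2L_\theta$. So $(\mu(Z)k_2)\theta$ is defined for $Z$
in a nonempty Zariski open set. Choose in this set an integral $Z$ so divisible
that $a\mu(-Z)a^{-1}$ is integral. Replace $k_2$ by $\mu(Z)k_2$ and $k_1$ by
$k_1a\mu(-Z)a^{-1}$. $\Box$
\medskip

Suppose that $g\theta$ is defined. By Li's theorem the factors $k_1$ and $k_2$
are realized by smooth Morita equivalences. Composition with these preserves
irreducibility, two-sidedness and the index. Also $K(g)=K(a)=\prod p_iq_i$,
where $\Delta_i=p_i/q_i$ in lowest terms. So it is enough to treat $g=a$.

Formula (\ref{rel}) defines a smooth algebra for any lattice in $\Q^n$. The
lattices $\Xi=\Z^n$ and $\Xi'=\Delta^{-1}\Z^n$ give $A^\infty_\theta$ and
$A^\infty_{a\theta}$. Let $X$ be the algebra for $\Xi+\Xi'$, regarded as a
bimodule over these two subalgebras. It is free of rank $\prod p_i$ on the left
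and $\prod q_i$ on the right, and its conjugate is obtained by interchanging
$\Xi$ and $\Xi'$. Conjugation by the $U_z$, $z\in\Xi\cap\Xi'$, has the $U_y$ as
joint eigenvectors, with eigenvalues $e(z\cdot\theta y)$. By nondegeneracy these
characters of $z$ are distinct. So an endomorphism of $H(X)$ is diagonal. Its
diagonal is invariant under translation by $\Xi$ and by $\Xi'$, and hence is
constant. Thus $X$ is irreducible and two-sided, of index $K(g)$. In particular
(i) implies (iii), and of course (iii) implies (ii).

We now define the slope. Let $\varphi$ be any correspondence. On
$pM_m(A^\infty_{\theta'})p$ we have the derivations $D_jb=p(\partial_jb)p$, which
satisfy $\tau\circ D_j=0$. The elements $c_j(x)=(D_ju_x)u_x^*$ are self-adjoint,
and
\begin{equation}
c_j(x+y)=c_j(x)+u_xc_j(y)u_x^*. \label{coc}
\end{equation}
In particular $\|c_j(x)\|=O(|x|)$. Let $P$ be the relative commutant of
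$\varphi(R_\theta)$ in $pM_m(R_{\theta'})p$, which is the endomorphism algebra
of $H(X)$. Let $E$ be the trace-preserving expectation onto $P$. By (\ref{coc}),
$T_j(x)=E(c_j(x))$ is additive in $x$, and we write $T_j(x)=\sum_iT_{ji}x_i$.
\medskip

{\bf Lemma 2.} (a) There are smooth $h_{j,N}$ such that the elements
$$c_{j,N}(x)=c_j(x)-(h_{j,N}-u_xh_{j,N}u_x^*)$$
have norm at most $\|c_j(x)\|$ and converge to $T_j(x)$ in $L^2$ as
$N\to\infty$. Moreover $\|c_j(x)-T_j(x)\|_2=o(|x|)$.

(b) The operators $T_{ji}$ are central in $P$, and are intertwined by every
bounded bimodule map $H(X)\to H(X')$.

(c) On $H(X\otimes Y)=H(X)\boxtimes H(Y)$ we have
$T^{X\otimes Y}_{ki}=\sum_jT^X_{ji}\boxtimes T^Y_{kj}$.
\medskip

Proof. In (a) and (b) we drop the index $j$. Let $h_N$ be the average of $c(y)$
over $y\in[-N,N]^n\cap\Z^n$. The left side of (\ref{coc}) is symmetric in $x$
and $y$, so $c_N(x)$ is the average of $u_yc(x)u_y^*$. The mean ergodic theorem
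gives the convergence. Since $c_N-T$ also satisfies (\ref{coc}), we have
$$
\|c(x)-T(x)\|_2\le2\|h_N\|_2+|x|_1\max_i\|c_N(\epsilon_i)-T(\epsilon_i)\|_2,
$$
where the $\epsilon_i$ are the standard basis vectors. This proves (a).

Fix $x$ and a smooth $z\in pM_m(A^\infty_{\theta'})p$. Write $u=u_{Nx}$ and
$$f_N(w)=N^{-1}\tau([Du,w]u^*z).$$
Then $|f_N(w)|\le{\rm const}\,\|w\|_1$, uniformly in $N$. For $w\in P$, part (a)
gives $f_N(w)\to\tau([T(x),w]z)$. For smooth $w'$, integration by parts gives
$$
f_N(w')=-N^{-1}\tau\big([u,w']D(u^*z)\big)+O(1/N).
$$
Here $[u,w']=[u,w'-w]$ and $\|D(u^*z)\|=O(N)$. It follows that
$|\tau([T(x),w]z)|\le{\rm const}\,\|w-w'\|_1$, with a constant independent of
$w'$. Hence $[T(x),w]=0$. Applying this to $X\oplus X'$ completes (b).

For (c), let $X$ and $Y$ be given by $\varphi$ and $\psi$, and extend $\psi$
entrywise to matrices. By (a) and dominated convergence in the Fourier series of
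a smooth $b$,
$$
D^Y_k\psi(b)-[h^Y_{k,N},\psi(b)]\longrightarrow\sum_jT^Y_{kj}\,\psi(\partial_jb)
\quad\hbox{in }L^2.
$$
Apply this to the entries of $b=\varphi(U_x)$. Multiply by $\psi(p)$ on the left
and by $v^*$ on the right, where $v=\psi\varphi(U_x)$. We find that
$c_k^{X\otimes Y}(x)-\sum_jT^Y_{kj}\psi(c^X_j(x))$ is an $L^2$-limit of elements
of the form $h-vhv^*$. The expectation $E$ for $X\otimes Y$ annihilates these.
It is the limit of averages of conjugations by the $\psi\varphi(U_y)$, so it
carries $T^Y_{kj}\psi(c^X_j(x))$ to $T^Y_{kj}\psi(T^X_j(x))$. $\Box$
\medskip

If $X$ is irreducible, $T=(T_{ji})$ is a real matrix, which we call the
{\it slope} of $X$. If $X$ has finite index, $P$ is finite-dimensional, and
$H(X)$ is the sum of the joint eigenspaces $H_T$ of the $T_{ji}$. We say that
$H_T$ and its sub-bimodules have slope $T$, and we write $d_T$ for the right
dimension of $H_T$. The $H_T$ are not assumed to come from smooth
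correspondences. By Lemma 2, slopes are preserved by bimodule maps and are
multiplied under $\boxtimes$. The trivial bimodule has slope 1.

To describe the effect on $K$-theory we use the exterior algebra. Let $V$ act on
$\Lambda\Q^n$ by $\gamma(x,y)=\iota_x+y\wedge{}$, where $\iota_x$ is contraction.
Put $W_\theta=\exp(-\sum_{i<j}\theta_{ij}\iota_i\iota_j)$. Then
\begin{equation}
W_\theta\gamma(v)W_\theta^{-1}=\gamma(\nu_\theta v),\qquad
\nu_\theta(x,y)=(x-\theta y,y). \label{nu}
\end{equation}
Elliott's theorem (\cite{E}; see also \cite[\S5.7]{PS}) says that
$K_0(A_\theta)\oplus K_1(A_\theta)$ can be identified with $\Lambda\Z^n$ in such
a way that the Chern character, whose definition is recalled in the Appendix,
becomes $W_\theta:\Lambda\Z^n\to\Lambda\R^n$. A correspondence thus induces an
{\it integer} matrix $\Phi$ on $K$-theory. We write $\Lambda(T)$ for the direct
sum of the exterior powers of $T$.
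\medskip

{\bf Proposition.} For a correspondence of finite index,
$$
\Psi:=W_{\theta'}\Phi W_\theta^{-1}=\sum_Td_T\Lambda(T)+\Psi',
$$
where $\Psi'$ raises the degree by at least 2. In particular, if $\theta'=\theta$
then $\sum_Td_T\Lambda(T)$ has a characteristic polynomial with integer
coefficients.
\medskip

This is a computation in cyclic cohomology, which we give in the Appendix.
\medskip

Proof of Theorem 1. The basic construction preserves the index and
irreducibility. For a two-sided $X$ the factor $M=pM_m(R_{\theta'})p$ has
$L^2(M)=H(X)\boxtimes\overline{H(X)}$, so $R_\theta\subset M$ is smooth. It
therefore suffices to treat an irreducible smooth inclusion $R_\theta\subset M$.

Decompose $L^2(M)=\bigoplus_{T\in G}H_T$, where $G$ is the finite set of slopes
which occur. Since the index is finite, $M$ is the space of bounded vectors of
$L^2(M)$. Hence $M$ is the direct sum of the weakly closed subspaces
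$M_T=M\cap H_T$. Multiplication extends to a bounded bimodule map
$L^2(M)\boxtimes L^2(M)\to L^2(M)$, so $M_TM_{T'}\subset M_{T'T}$. As $1\in M_1$,
the trace vanishes on $M_TM_{T'}$ unless $T'T=1$. Thus each $T\in G$ is
invertible and $M_T^*=M_{T^{-1}}$. In particular $M_1$ is a von Neumann algebra.
It contains $R_\theta$, so by irreducibility it is a factor.

The polar decomposition of a nonzero element of $M_T$ gives a partial isometry
$v\in M_T$, with $v^*v$ and $vv^*$ in $M_1$. Cut $v$ down so that these
projections have trace $1/k$ for some integer $k$. Then there are partial
isometries $w_i,w_i'\in M_1$ for which $\sum_{i=1}^kw_ivw_i'$ is unitary. So every
$M_T$ contains a unitary. It follows that $G$ is a group and that $d_T=d_1$ for
all $T\in G$. Therefore
$$
\sum_{T\in G}d_T\Lambda(T)=[M:R_\theta]\cdot\frac1{|G|}\sum_{T\in G}\Lambda(T).
$$
The average on the right is an idempotent, and it is the identity on
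$\Lambda^0$. By the Proposition, $[M:R_\theta]$ is an algebraic integer. Taking
the trace shows that it is rational. $\Box$
\medskip

For Theorem 2 we need to know that the slope is invertible even when $X$ is not
two-sided. This follows by counting Fourier modes.
\medskip

{\bf Lemma 3.} An irreducible correspondence of slope $T$ between
$n$-dimensional tori satisfies $d'(X)\le d(X)|\det T|$. So $T$ is invertible and
the index is finite. If $X$ is two-sided, the index is $d(X)^2|\det T|$.
\medskip

Proof. Let $0<\kappa\le d'(X)$ be finite. Then $H(X)$ contains a left submodule
isomorphic to a finite sum $\bigoplus L^2(R_\theta)q_i$ with
$\sum\tau(q_i)=\kappa$. If $\xi_i$ corresponds to the projection $q_i$, then
$\sum\|\xi_i\|_2^2=\kappa$ and the $u_x\xi_i$ form a Parseval frame for this
submodule. Let $\Pi_\Omega$ be the projection of $L^2(R_{\theta'})^m$ onto the
Fourier modes in a finite set $\Omega$. We obtain
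$$
\sum_{x,i}\|\Pi_\Omega u_x\xi_i\|_2^2\le\Tr(p\Pi_\Omega p)=d(X)|\Omega|.
$$
Let $\Omega$ consist of the lattice points within $\varepsilon N$ of
$T[-N,N]^n$. For $\xi\in X$ we have
$\partial_j(u_x\xi)=c_j(x)u_x\xi+(\partial_jp)u_x\xi+u_x\partial_j\xi$. So Lemma
2(a) gives $\|(\partial_j-(Tx)_j)u_x\xi\|_2=o(N)$, uniformly for $x\in[-N,N]^n$.
By Chebyshev's inequality $\|(1-\Pi_\Omega)u_x\xi\|_2\to0$ uniformly for these
$x$. By density this holds for every $\xi\in H(X)$. Hence
$\kappa(2N+1)^n(1-o(1))\le d(X)|\Omega|$. Let $N\to\infty$ and then
$\varepsilon\to0$ to get the inequality.

If $X$ is two-sided, its conjugate has slope $T^{-1}$, because
$H(X)\boxtimes\overline{H(X)}$ contains the trivial bimodule. The inequality for
the conjugate is then the opposite one. $\Box$
\medskip

Proof of Theorem 2. Let $X$ be irreducible, with slope $T$ and $d=d(X)$. By
Lemma 3 and the Proposition, $\Psi=d\Lambda(T)+\Psi'$, and $\Phi$ is invertible
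over $\Q$. We do not know that $\Phi$ normalizes $\gamma(V)$, so we project back
onto $\gamma(V)$. Let $(v,w)=\gamma(v)\gamma(w)+\gamma(w)\gamma(v)$ be the
bilinear form of $V$, and define a rational operator $J$ on $V$ by
$$
(Jv,w)=2^{1-n}\tr\big(\Phi\gamma(v)\Phi^{-1}\gamma(w)\big).
$$
By (\ref{nu}), $\tilde J=\nu_{\theta'}J\nu_\theta^{-1}$ is given by the same
formula with $\Psi$ in place of $\Phi$. Give $V_+=0\oplus\R^n$ degree $1$ and
$\R^n\oplus0$ degree $-1$, so that $\gamma$ respects degrees. Put
$\hat T={\rm diag}((T^t)^{-1},T)$. For homogeneous $v$,
\begin{equation}
\Psi\gamma(v)\Psi^{-1}=\gamma(\hat Tv)+(\hbox{terms of degree}\ge\deg v+2).
\label{lead}
\end{equation}
Operators of nonzero degree have trace zero. So $((\tilde J-\hat T)v,w)=0$ as
soon as $v$ or $w$ lies in $V_+$. In other words, $\tilde J-\hat T$ belongs to
the space ${\cal N}$ of operators which kill $V_+$ and have range in $V_+$. This
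space is stable under the adjoint $\dagger$ for the bilinear form and under
multiplication by $\hat T^{\pm1}$, and ${\cal N}^2=0$. Hence
$\tilde J^\dagger\tilde J-1\in{\cal N}$. Thus $Z=J^\dagger J-1$ is rational and
self-adjoint, and $Z^2=0$. It follows that
$$
g=J(1-Z/2)
$$
is rational and orthogonal, and that
$\nu_{\theta'}g\nu_\theta^{-1}\in\hat T+{\cal N}$. Therefore $\det g=1$ and
$g(\theta y,y)=(\theta'Ty,Ty)$. This says that
\begin{equation}
T=C\theta+D,\qquad\theta'=g\theta, \label{slope}
\end{equation}
so (ii) implies (i).

Now suppose that $\theta$ is semistable. Filter $V_\R$ by giving weight $1$ to
$L_\theta$ and weight $-1$ to $V_\R/L_\theta$. The hypothesis says that no
rational subspace has positive total weight. The tensor product theorem of
Faltings--W\"ustholz \cite{FW}, in the form due to Faltings and Totaro
\cite[\S I.2]{DOR}, says that for filtered spaces of total weight zero this
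property passes to tensor products. So it holds for $V^*\otimes\Lambda V$, since
$V^*\cong V$. In particular this space contains no nonzero rational vector of
positive weight.

Antisymmetrized products of the $\gamma(v)$ identify $\Lambda V$ with
$\End(\Lambda\Q^n)$. By (\ref{nu}), the weight of an operator is its lowest
degree after conjugation by $W_\theta$. The rational tensor
$v\mapsto\Phi^{-1}\gamma(gv)\Phi-\gamma(v)$ has weight at least 2, by
(\ref{lead}) and because ${\cal N}$ has degree 2. So it vanishes. Thus $\Phi$
implements $g$, a property which determines $\Phi$ up to a scalar.

Write $g=k_1ak_2$ as in Lemma 1. The ring $\End(\Lambda\Z^n)$ is generated by
$\gamma(\Z^{2n})$ and has only inner automorphisms. So $k_1$ and $k_2$ are
implemented by elements of $GL(\Lambda\Z^n)$. The matrix $a$ is implemented by
$(\prod q_i)\Lambda(\Delta)$, which is integral, has entries with no common
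factor, and has determinant $K(g)^{2^{n-1}}$. Hence $\Phi$ is an integer $r$
times the product of these three matrices. Comparing determinants,
$$
(r^2K(g))^{2^{n-1}}=|\det\Phi|=|\det\Psi|=(d^2|\det T|)^{2^{n-1}}.
$$
If $X$ is two-sided, Lemma 3 shows that its index is $r^2K(g)$. $\Box$
\medskip

Proof of Theorem 3(a). The summands of the $H(X)$ form a unitary fusion category
$\cD$. The right dimension is a positive character of its fusion ring, so it is
the Frobenius--Perron dimension, and likewise for $\cC$. Each simple $Y\in\cD$
has a slope $T_Y$, and by Lemma 2
$$
\pi(Y)=d(Y)\Lambda(T_Y)
$$
defines an anti-representation of the fusion algebra of $\cD$. By the
Proposition, $\tr\pi(H(X))\in\Z$ for every $X\in\cC$.

Let $\omega_\cD=\sum d(Y)Y/\sum d(Y)^2$, the sums being over simple objects, and
define $\omega_\cC$ in the same way. The element $\omega_\cD$ is an idempotent
with algebraic coefficients, and $Y\omega_\cD=d(Y)\omega_\cD$. We have
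$H(\omega_\cC)=\omega_\cD$. Indeed, both sides have dimension 1, and both are
positive eigenvectors of multiplication by $\sum_XH(X)$, whose matrix is strictly
positive.

Let $\sigma$ be an automorphism of $\overline\Q$, acting on coefficients. Since
$H$ and $\tr\pi\circ H$ are defined over $\Z$,
$$
\tr\pi(\sigma\omega_\cD)=\tr\pi(H(\sigma\omega_\cC))=\sigma(\tr\pi(\omega_\cD)).
$$
This is nonzero, because the idempotent $\pi(\omega_\cD)$ is the identity on
$\Lambda^0$. Let $Y$ have slope 1, so that $\pi(Y)$ is the scalar $d(Y)$. Applying
$\pi$ to $Y\cdot\sigma\omega_\cD=\sigma(d(Y))\,\sigma\omega_\cD$ gives
$d(Y)=\sigma(d(Y))$. Thus the algebraic integer $d(Y)$ is rational. For an
arbitrary simple $Y$ the bimodule $Y\boxtimes\overline Y$ has slope 1, and so
$d(Y)^2\in\Z$. $\Box$
\medskip

The Diophantine condition enters only through the following familiar fact
(compare \cite{BEJ}).
\medskip

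{\bf Lemma 4.} Let $\theta$ be Diophantine, and let $t\in\R^n$ have finite order
modulo $\Z^n+\theta\Z^n$. Let $x\in\Z^n$ act on $A^\infty_\theta$ by
$a\mapsto\alpha_t(U_x)aU_x^*$. Then every 1-cocycle is the sum of a coboundary and
a homomorphism into the fixed vectors.
\medskip

Proof. The vector $U_y$ has character $\chi_y(x)=e(x\cdot(\theta y+t))$, and at
most one $\chi_y$ is trivial. If $kt\in\theta y_0+\Z^n$ with $k\ge1$, then
$\chi_y(x)^k=e(x\cdot\theta(ky+y_0))$. So for the nontrivial $\chi_y$ we can choose
$i=i(y)$ with $|1-\chi_y(\epsilon_i)|^{-1}$ polynomially bounded. Given a cocycle
$c$, the Fourier coefficients $h_y=c(\epsilon_i)_y/(1-\chi_y(\epsilon_i))$ define a
smooth element. The cocycle identity gives $c(x)_y=(1-\chi_y(x))h_y$ for all $x$.
$\Box$
\medskip

Proof of Theorem 3(b). The slope grades $\cC$ by a finite group, whose elements
have the stated form by (\ref{slope}). Let $\cC_1$ be the part of slope 1. We will
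lift the derivations $\partial_j$ to its objects, by an averaging of the kind
which proves Ocneanu rigidity \cite{ENO}. (Coverings of noncommutative tori for
which such a lift is assumed were classified in \cite{SW}.)

For $Z\in\cC_1$ let $r_Z:1\to Z\otimes\overline Z$ be a standard duality map, with
$r_Z^*r_Z=d(Z)$. For right $A^\infty_\theta$-modules $M,M'$, a right-linear map
$k:M\otimes Z\to M'\otimes Z$ has the partial trace
$\Tr_Zk=(1\otimes r_Z^*)(k\otimes1)(1\otimes r_Z):M\to M'$. For a family $k_Z$ which
is natural in $Z$, put
$$
\langle k\rangle=\sum_Zd(Z)\Tr_Zk_Z\Big/\sum_Zd(Z)^2,
$$
the sums being over the simple objects of $\cC_1$. We will use the standard
sliding identity
\begin{equation}
\langle Z\mapsto k_{Y\otimes Z}\rangle=\langle k\rangle\otimes1_Y
\qquad(Y\in\cC_1). \label{slide}
\end{equation}
To check it, decompose $Y\otimes Z$ by isometries $s:Z'\to Y\otimes Z$ with $Z'$
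simple, so that $k_{Y\otimes Z}=\sum(1\otimes s)k_{Z'}(1\otimes s^*)$. Frobenius
reciprocity gives
$$
(s^*\otimes1)(1_Y\otimes r_Z)=(d(Z')/d(Z))^{1/2}(1\otimes\tilde s^*)(r_{Z'}\otimes1_Y),
$$
where, for fixed $Z'$, the isometries
$\tilde s:\overline Z\to\overline{Z'}\otimes Y$ satisfy
$\sum\tilde s\tilde s^*=1$. Summing first over $Z$ and $s$ gives (\ref{slide}).

Fix $j$. Put the connection $p\partial_j$ on each simple object of $\cC_1$. By
semisimplicity we get right connections $\nabla^Z$ on all objects, commuting with
morphisms. For $\xi\in X$, where $X\in\cC_1$, define
$$
k_Z(\xi):Z\to X\otimes Z,\qquad
z\mapsto\nabla^{X\otimes Z}(\xi\otimes z)-\xi\otimes\nabla^Zz .
$$
This is right-linear and natural in $Z$. Its average is a right-linear map
$A_\theta^\infty\to X$, that is, an element $\tilde\nabla\xi$ of $X$. For
$\eta\in Y$ we have
$$k_Z(\xi\otimes\eta)z=k_{Y\otimes Z}(\xi)(\eta\otimes z)+\xi\otimes k_Z(\eta)z,$$
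so (\ref{slide}) yields
\begin{equation}
\tilde\nabla(\xi\otimes\eta)=\tilde\nabla\xi\otimes\eta+\xi\otimes\tilde\nabla\eta.
\label{leib}
\end{equation}
The operators $\tilde\nabla$ commute with morphisms. On the unit object
$\tilde\nabla$ is a derivation $\delta$ of $A^\infty_\theta$, and
$$
\delta(U_x)U_x^*=\sum_Zd(Z)\Tr_Z(c_j^Z(x))\Big/\sum_Zd(Z)^2.
$$
For simple $Z$ the functional $\tau\circ\Tr_Z$ is normal, invariant under
conjugation by the $u_x$, and of total mass $d(Z)$. By irreducibility it equals
$\tau$. Since $Z$ has slope 1, we get $\tau(\delta(U_x)U_x^*)=x_j$. Lemma 4 now
shows that $\delta=\partial_j+[h,\cdot\,]$ with $h$ smooth. Put
$\nabla_j\xi=\tilde\nabla\xi-h\xi+\xi h$. These operators commute with morphisms,
satisfy (\ref{leib}), and equal $\partial_j$ on the unit object. In particular
they satisfy the Leibniz rule for both the left and the right action.

On a simple $X\in\cC_1$ the curvature $[\nabla_i,\nabla_j]$ is therefore a scalar
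$f(X)$. By (\ref{leib}), $f(Z)=f(X)+f(Y)$ whenever $Z\subset X\otimes Y$. As there
are finitely many simple objects, $f=0$. Write $\nabla_j=p\partial_j+b_j$. The left
Leibniz rule reads $c_j(x)+b_j-u_xb_ju_x^*=x_j$. So $b_j-b_j^*$ is a scalar, and
after subtracting a scalar we may suppose $b_j$ self-adjoint.

Extended by $(1-p)\partial_j$ to the free module, $\nabla_j$ differs from
$\partial_j$ by a smooth self-adjoint matrix. Hence $\sum\nabla_j^2$ has compact
resolvent and smooth eigenvectors. The commuting unitaries
$\xi\mapsto u_x\xi U_x^*$ preserve its finite-dimensional eigenspaces in $X$. So
there are $0\ne\xi\in X$ and $t\in\R^n$ with $u_x\xi=\xi\alpha_t(U_x)$ for all $x$.
By irreducibility, $a\mapsto\xi a$ is an isomorphism from the correspondence
$\alpha_t$ onto $X$. Since $\alpha_t$ is inner exactly when
$t\in\Z^n+\theta\Z^n$, this proves the assertion about $\cC_1$.

Finally let $X$ be simple of any slope $T$. The bimodule
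$pM_m(A_\theta^\infty)p\cong X\otimes\overline X$ is a sum of translations of
finite order. Lemma 4 gives smooth $h_j$ with
$c_j(x)=(Tx)_j+h_j-u_xh_ju_x^*$. Then $\nabla_j=p\partial_j-h_j$ satisfies
$[\nabla_j,u_x]=(Tx)_ju_x$. Its curvature commutes with the $u_x$, and so is
scalar. $\Box$
\medskip

We turn to the hypotheses, starting with semistability. It holds whenever the
$\theta_{ij}$, $i<j$, are algebraically independent over $\Q$. Indeed, the numbers
$\dim(L_\theta\cap F_\R)$ are the same for all such $\theta$, and $g\theta$ is again
such a matrix for every $g\in SO(n,n|\Q)$. The maximal destabilizing subspace of
$V$, if there were one, would thus be invariant under $SO(n,n|\Q)$. But this group
acts irreducibly. We have not determined whether semistability is needed for the
index formula, whether irreducibility can be dropped from Theorem 2(ii), or
whether Theorem 3(b) has an analogue for Liouville $\theta$.

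Irreducible correspondences in general need not be affine, even for Diophantine
$\theta$. For $n=2$ and a smooth loop $w$ in $SO(3)$, define a correspondence on
the standard generators by $\varphi(U_1)=U_1$ and $\varphi(U_2)=w(U_1)U_2$. It has
slope 1, and it is irreducible when the skew product defined by $w$ is ergodic, as
in the examples of Eliasson \cite{El}. A connection as in Theorem 3(b) on this free
module would be flat, and the eigenvector argument above would then contradict
irreducibility. So Theorems 1 and 2 cannot be reduced to the case of constant
curvature, as is done for Morita equivalences in \cite{EL}.

Lastly, smoothness is essential. The category $PSU(2)_{15}$ has a simple object of
dimension $2\cos(\pi/17)$. The action constructed in \cite{EJ} therefore gives a
continuous irreducible correspondence of index $4\cos^2(\pi/17)$, so Theorem 1 is
false at the $C^*$-level. This dimension is not a sum of square roots of positive
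integers. Neither is the dimension $1+2\cos(\pi/15)$ in the even part of $E_8$, nor
the dimension $(k+\sqrt{k^2+4})/2$ in a Haagerup--Izumi category for a group of odd
order $k$. By Theorem 3(a), none of these categories acts smoothly on any simple
noncommutative torus. This includes the Fibonacci and Haagerup categories. For even
$k$ the Haagerup--Izumi categories are not weakly integral, so they have no strongly
outer smooth action.
\medskip

{\bf Appendix.}

We prove the Proposition. Put $\partial a=\sum_j\partial_ja\otimes\epsilon_j$, and
let
$$
\tau_k(a_0,\dots,a_k)=\tau(a_0\,\partial a_1\cdots\partial a_k)\in\Lambda^k\C^n.
$$
These are cyclic cocycles on $A_\theta^\infty$. The component $\ch_k$ of the Chern
character is the pairing of $\tau_k$ with $K$-theory, times a nonzero constant
depending only on $k$. For $x_1,\dots,x_k\in\Z^n$ consider the chain
$$
z=\sum_{s\in S_k}{\rm sgn}(s)\,(U_{x_{s(1)}}\cdots U_{x_{s(k)}})^{-1}
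\otimes U_{x_{s(1)}}\otimes\cdots\otimes U_{x_{s(k)}}.
$$
It is a Hochschild cycle: the inner faces cancel in pairs, and the first face
cancels the last after a cyclic permutation. Clearly
$\tau_k(z)=k!\,x_1\wedge\dots\wedge x_k$.

Let $\psi$ be a continuous cyclic $k$-cocycle on $A^\infty_\theta$. We claim that
there are linear forms $\ell_i$ on $\Lambda^{k-2i}\C^n$ such that $\psi$ has the
same pairing with $K$-theory as $\sum_{i\ge0}S^i(\ell_i\circ\tau_{k-2i})$, where $S$
is the periodicity operator, and such that
\begin{equation}
\psi(z)=k!\,\ell_0(x_1\wedge\dots\wedge x_k). \label{sym}
\end{equation}
Averaging $\psi$ over the translations changes neither its pairing with $K$-theory
nor $\psi(z)$. So we may suppose that
$$\psi(U_{y_0},\dots,U_{y_k})=f(y_0,\dots,y_k)\,\tau(U_{y_0}\cdots U_{y_k}),$$
with $f$ of polynomial growth on the set $\sum y_i=0$. Written in terms of $f$, the
face maps, the cyclic permutation and the $\tau_k$ do not depend on $\theta$. So the
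invariant cyclic complex is that of the ordinary torus. There, by Connes'
computation \cite[Part II, Theorem 46]{C}, every continuous cyclic $k$-cocycle is
cohomologous to a sum of terms $S^i\psi_i$, where $\psi_i$ is given by a closed
current of dimension $k-2i$. Averaging this relation makes the currents constant
and the bounding cochain invariant. We can then carry it back to
$A^\infty_\theta$. This gives the first assertion. Formula (\ref{sym}) follows
because the range of $S$ consists of Hochschild coboundaries.

Apply this to the components of
$\psi(a_0,\dots,a_k)=\tau(\varphi(a_0)\,\partial\varphi(a_1)\cdots\partial\varphi(a_k))$.
We find that $\ch_k\circ\Phi$ equals $\ell_0\circ\ch_k$ plus linear expressions in
$\ch_{k-2},\ch_{k-4},\dots$, where $\ell_0$ is now vector-valued. It remains to
compute $\psi(z)$.

As a Hochschild cocycle, $\psi$ is obtained from the cup product of $k$ copies of
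the derivation $\partial\circ\varphi$. So $\psi(z)$ is unchanged if we add to this
derivation an inner one, $a\mapsto[h,\varphi(a)]$. We have
$\partial_j\varphi(a)-D_j\varphi(a)=[[\partial_jp,p],\varphi(a)]$. Hence, in the
notation of Lemma 2(a), we may replace $\partial_j\circ\varphi$ by the derivation
$U_x\mapsto c_{j,N}(x)u_x$ for any $N$. As $N\to\infty$ the $c_{j,N}(x)$ stay bounded
and converge in $L^2$ to $T_j(x)$, so we may pass to the limit in the trace of a
product. The $T_j(x)$ commute with the $u_y$ and, by Lemma 2(b), with each other.
With $T(x)=\sum_jT_j(x)\otimes\epsilon_j$ we obtain
$$
\psi(z)=k!\,\tau\big(T(x_1)\wedge\dots\wedge T(x_k)\big)
=k!\sum_Td_T\;Tx_1\wedge\dots\wedge Tx_k .
$$
By (\ref{sym}), $\ell_0=\sum_Td_T\Lambda^k(T)$, as required. $\Box$

\end{document}
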